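\documentclass{article}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{theorem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}{Definition}[section]

\begin{document}
\title{Scattering for the nonradial, defocusing, energy-subcritical wave equation in dimensions four and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent \textbf{Abstract:} We prove large data scattering for the defocusing wave equation on $\mathbf{R}^{1+d}$, $d\geq4$, for every power whose critical exponent satisfies $\frac34<s<1$. The data lie in the critical Sobolev space and in $\dot H^{1/2}\times\dot H^{-1/2}$. We assume no symmetry, spatial weight, finite energy, or a priori bound.

\section{Introduction}
We consider real-valued solutions of the defocusing wave equation
\begin{equation}\label{eq}
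u_{tt}-\Delta u+|u|^{p-1}u=0,\qquad (u,u_t)|_{t=0}=(u_0,u_1),\qquad x\in\mathbf R^d .
\end{equation}
Write $\mathcal H^\theta=\dot H^\theta\times\dot H^{\theta-1}$. The scaling $u\mapsto\lambda^{2/(p-1)}u(\lambda t,\lambda x)$ maps solutions to solutions and preserves the norm of $\mathcal H^s$, where
\begin{equation}
s=\frac d2-\frac2{p-1}.
\end{equation}
We work in the range $\frac12<s<1$, between the conformal and energy-critical powers. There \cite{LS} proved that (\ref{eq}) is locally well-posed in $\mathcal H^s$. Solutions with finite energy
\begin{equation}
E(u)=\int\frac12u_t^2+\frac12|\nabla u|^2+\frac1{p+1}|u|^{p+1}\,dx
\end{equation}
are global. However, the energy does not control the critical norm, and it leaves the long time behavior undetermined.

\begin{definition}[Scattering]
A global solution scatters in $\mathcal H^\theta$ if there are solutions $u^\pm$ of the linear wave equation with $\|(u-u^\pm,u_t-u_t^\pm)(t)\|_{\mathcal H^\theta}\to0$ as $t\to\pm\infty$.
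\end{definition}

All data in $\mathcal H^s$ are expected to give global, scattering solutions. The large data scattering results that we know of need one of three extra hypotheses. The first is a finite weighted energy, as in \cite{GV} and \cite{Y}. The second is a bound on the critical norm over the whole lifespan. This is used in \cite{DLMM} for $d=3$, and in \cite{R} for radial solutions in higher dimensions. The third is radial symmetry, under which Dodson settled the problem.

\begin{theorem}
For $d\geq3$ and $\frac12\leq s<1$, radial data in $\mathcal H^s$ give global solutions that scatter.
\end{theorem}
\emph{Proof:} See \cite{D1} for the cubic equation in three dimensions, and \cite{D2}, \cite{D3}, \cite{D4} for the other cases. $\Box$\vspace{3mm}

For nonradial solutions without weights, \cite{Sh} proves scattering outside a light cone for a range of powers when $3\leq d\leq5$. Here we prove full scattering without any of the three hypotheses.

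\begin{theorem}\label{main}
Let $d\geq4$ and
\begin{equation}
1+\frac8{2d-3}<p<1+\frac4{d-2},\qquad\text{that is,}\qquad\frac34<s<1 .
\end{equation}
For every $(u_0,u_1)\in\mathcal H^s\cap\mathcal H^{1/2}$, the solution of $(\ref{eq})$ is global, lies in $L^{(d+1)(p-1)/2}(\mathbf R^{1+d})$, and scatters in $\mathcal H^s$ and in $\mathcal H^{1/2}$. If the data also lie in $\mathcal H^1$, then the solution scatters in $\mathcal H^1$.
\end{theorem}

\noindent\textbf{Remark:} The $\mathcal H^{1/2}$ hypothesis concerns only low frequencies, is translation invariant, and involves no smallness. To our knowledge the theorem is new even for smooth data with finite energy. It is not the whole conjecture. We do not remove the $\mathcal H^{1/2}$ hypothesis, we do not treat $s\leq\frac34$ or $d\leq3$, and our spacetime bound depends on the profile of the data.\v\medskip

The plan of the proof is taken from \cite{D1}. There the solution is split by Fourier truncation (see \cite{B}, \cite{KPV}) into a piece $v$ of finite energy and a small rough piece $w$. The growth of the energy of $v$ is absorbed by a Morawetz integral. The argument is then run a second time, in hyperbolic coordinates, to obtain scattering. Radial symmetry enters because $w$ can concentrate only at the origin, where the Morawetz weight is centered. We replace this fact with three ingredients.

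The first is a Morawetz estimate with no center. On a family of parallel null hyperplanes, the wave equation has the conservation laws of a Schr\"odinger equation in $d-1$ variables; this is Dirac's front form \cite{Di}. We can therefore adapt the interaction Morawetz argument of \cite{CKSTT} (see also \cite{PV}). The sign of one term requires $d-1\geq3$. A directional interaction estimate was recently used in \cite{SZ} for the cubic Schr\"odinger equation above the critical regularity.

The second is that the potential $|v|^{p-1}$ is a small perturbation at high frequencies, globally in time. This follows from the energy flux through light cones and a $TT^*$ argument in the style of \cite{T}. Flux bounds were used to control interactions with wave packets in \cite{Br}. At low frequencies the potential is still perturbative where the Morawetz weight is small, by the weighted estimate of \cite{CIW}. Where the weight is large we use the Morawetz estimate itself. The two regions fit together when $s>\frac34$.

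The third is that these estimates survive when the nonlinearity is multiplied by any coefficient that decreases along causal directions. A special conformal transformation produces such a coefficient and maps the future to a bounded region. Compactification is a classical route to scattering for weighted data, see \cite{BSZ}. We need no weights because we transform the data only in $\mathcal H^{1/2}$, which is conformally invariant.

\section{Local well-posedness}
From now on $d$ and $p$ are as in Theorem \ref{main}, and constants may depend on them. Set $F(u)=|u|^{p-1}u$, $G(u)=\frac{|u|^{p+1}}{p+1}$, and
\begin{equation}
n=d-1,\quad\kappa=2-2s<\frac12,\quad q=\frac{(d+1)(p-1)}2,\quad r=\frac{2(d+1)}{d-1}.
\end{equation}
Then
\begin{equation}\label{exps}
r<p+1<q,\qquad pr'>p+1,\qquad\frac1{r'}=\frac1r+\frac2{d+1},\qquad\frac{2(p+1)}{p-1}=d+\kappa .
\end{equation}
The letters $K,L,M,N$ denote dyadic numbers. The projection $P_{\leq1}$ has a smooth symbol, equal to one on $|\xi|\leq1$ and supported in $|\xi|\leq2$, and $u_N=P_Nu$. We write $\partial=\nabla_{t,x}$ and $u^h(t,x)=u(t,x-h)$. Lebesgue norms are over spacetime unless marked otherwise. A free wave is a solution of $\psi_{tt}=\Delta\psi$.

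The estimate of \cite{Stri} gives, on any time interval containing $0$,
\begin{equation}\label{str}
\|u\|_X:=\|u\|_{L^r}+\|(u,u_t)\|_{L^\infty_t\mathcal H^{1/2}}\lesssim\|(u,u_t)(0)\|_{\mathcal H^{1/2}}+\|u_{tt}-\Delta u\|_{L^{r'}}.
\end{equation}
Bernstein's inequality gives $\|u_N\|_{L^\infty}\lesssim N^{n/2}\|u_N\|_X$. By interpolation and the Littlewood--Paley theorem,
\begin{equation}\label{emb}
\|u\|_{L^q}^2\lesssim\sum_NN^{2s-1}\|u_N\|_X^2 .
\end{equation}
The kernel $k_N$ of $P_N$ has mean zero, so
\begin{equation}\label{diff}
|P_NF(u)|\lesssim\int|k_N(h)|\,(|u|^{p-1}+|u^h|^{p-1})\,|u^h-u|\,dh .
\end{equation}
By H\"older's inequality this implies
\begin{equation}\label{nl}
\|P_NF(u)\|_{L^{r'}}\lesssim\|u\|_{L^q}^{p-1}\sum_M\min(1,M/N)\|u_M\|_{L^r}.
\end{equation}

\begin{lemma}\label{local}
Data in $\mathcal H^s\cap\mathcal H^{1/2}$ give a unique maximal solution which is continuous in this space and lies in $L^q\cap L^r$ on compact time intervals. On such intervals the right side of $(\ref{emb})$ is finite. Small data give global solutions in $L^q\cap L^r(\mathbf R^{1+d})$, and the speed of propagation is at most one. If the $L^q$ norm over the forward lifespan is finite, then $u$ is forward global and scatters forward in $\mathcal H^s$ and $\mathcal H^{1/2}$, and also in $\mathcal H^1$ if the data lie there.
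\end{lemma}
\emph{Proof:} This is the argument of \cite{LS}. The norm
$$\|u\|_{L^q}+\|u\|_{L^r}+\Big(\sum_NN^{2s-1}\|u_N\|_{L^r}^2\Big)^{1/2}$$
of the free solution is small if the interval is short or the data are small. By (\ref{str}), (\ref{emb}), (\ref{nl}) and Schur's test, the Duhamel map preserves a small ball in this norm. It is a contraction in $L^r$, because
$$\|F(u)-F(u')\|_{L^{r'}}\lesssim(\|u\|_{L^q}+\|u'\|_{L^q})^{p-1}\|u-u'\|_{L^r}.$$
Restricted to domains of dependence, the same inequality gives uniqueness and finite speed. On an interval where $\|u\|_{L^q}$ is small, the iteration also bounds $\|u\|_X$ and $\sum N^{2\theta-1}\|u_N\|_X^2$, for $\theta=s$ or $1$, by the corresponding norms of the data. If the total $L^q$ norm is finite, finitely many such intervals suffice. The Duhamel integral then converges at the endpoint of the lifespan. $\Box$

\section{Virial identities on null hyperplanes}
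Let $I=[0,T]$, and let $a(t,x)$ be a Lipschitz function with
\begin{equation}\label{acond}
0\leq a\leq1,\qquad|\nabla_xa|\leq b\leq1,\qquad b:=-\partial_ta .
\end{equation}
In this section $(v,v_t)\in C(I;\mathcal H^{1/2})$ has Fourier support in $|\xi|\leq2$ and solves
\begin{equation}\label{veq}
v_{tt}-\Delta v+aF(v)=f,\qquad f\in L^1_tL^2_x .
\end{equation}
Then $\partial v\in C_tL^2_x$, $v\in C_t(L^{p+1}_x\cap L^\infty_x)$ and $\partial^2v\in L^1_tL^2_x$. Together with Hardy's inequality, this justifies the integrations by parts below. Set
\begin{equation}
\mathcal E=E(v(0))+\int_I\int|f||\partial v|\,dx\,dt .
\end{equation}

\begin{lemma}\label{flux}
We have $\int_I\int bG(v)\leq\mathcal E$. For every $1$-Lipschitz function $\varphi$ on $\mathbf R^d$,
\begin{equation}
\int_{0\leq\varphi\leq T}\Big(\frac12|\nabla v+v_t\nabla\varphi|^2+\frac12(1-|\nabla\varphi|^2)v_t^2+aG(v)\Big)(\varphi(x),x)\,dx\leq\mathcal E .
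\end{equation}
\end{lemma}
\emph{Proof:} Truncate $\varphi$ so that it takes values in $[0,T]$, and integrate
$$\partial_t\big(\tfrac12|\partial v|^2+aG(v)\big)-\nabla\cdot(v_t\nabla v)+bG(v)=fv_t$$
over $0<t<\varphi(x)$. The first claim is the case $\varphi=T$. $\Box$\vspace{3mm}

Write $x=(x_1,y)$ with $y\in\mathbf R^n$, and put $\tau=t-x_1$ and $D_\pm=\partial_t\pm\partial_{x_1}$. For the rest of this section, $\nabla$ and $\Delta$ act in $y$ only. For a function $\zeta$ on $I\times\mathbf R^d$, define
$$\overline\zeta(\tau,y)=\int_0^T\zeta(t,t-\tau,y)\,dt,\qquad[\zeta](\tau,y)=\zeta(T,T-\tau,y)-\zeta(0,-\tau,y).$$
Then
\begin{equation}\label{rules}
\overline{D_+\zeta}=[\zeta],\qquad\overline{D_-\zeta}=2\partial_\tau\overline\zeta+[\zeta].
\end{equation}
Let
\begin{equation}
\rho=\overline{(D_+v)^2},\qquad j=-\overline{D_+v\,\nabla v},\qquad g=\overline{a|v|^{p+1}}.
\end{equation}
Lemma \ref{flux} with $\varphi=x_1+\tau$ gives
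\begin{equation}\label{nullflux}
\sup_\tau\int\big(\rho+|j|+g+\overline{|\nabla v|^2}\big)\,dy\lesssim\mathcal E .
\end{equation}
Define $H=\langle y\rangle^{-1}*_y\rho$ and $W=\langle y\rangle^{-1}*_yg$. We regard them as functions of $(t,x)$ through $\tau=t-x_1$. Both are $O(\mathcal E)$ pointwise. By Fubini's theorem and a translation,
\begin{equation}\label{Bdef}
\mathcal B:=\sup_h\int_I\int a|v|^{p+1}H^h=\sup_h\int_I\int W^h(D_+v)^2 ,
\end{equation}
and $\mathcal B\lesssim T\mathcal E^2<\infty$.

\begin{theorem}\label{mor}
With a constant independent of $T$ and $a$,
\begin{equation}
\mathcal B\lesssim\mathcal E^2+\sup_h\int_I\int|f||v|H^h .
\end{equation}
\end{theorem}
\emph{Proof:} Let $\mathcal L=\frac12D_+vD_-v-\frac12|\nabla v|^2-aG(v)$. Equation (\ref{veq}) reads $D_+D_-v=\Delta v-aF(v)+f$, and it implies
\begin{align*}
\tfrac12D_-(D_+v)^2-\nabla\cdot(D_+v\nabla v)+D_+(\tfrac12|\nabla v|^2+aG)&=fD_+v+GD_+a,\\
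\tfrac12D_-(D_+v\nabla v)+\tfrac12D_+(D_-v\nabla v)-\nabla\cdot(\nabla v\otimes\nabla v)-\nabla\mathcal L&=f\nabla v+G\nabla a,
\end{align*}
and
$$\mathcal L=\tfrac12D_+(vD_-v)-\tfrac14\Delta(v^2)+\tfrac{p-1}{2(p+1)}a|v|^{p+1}-\tfrac12fv .$$
With $\Sigma=\overline{\nabla v\otimes\nabla v}$, the rules (\ref{rules}) turn these into
\begin{gather}
\partial_\tau\rho+\nabla\cdot j=m_0,\qquad\partial_\tau j+\nabla\cdot\Sigma+\nabla\overline{\mathcal L}=m_1,\label{cons}\\
\overline{\mathcal L}=\tfrac{p-1}{2(p+1)}g-\tfrac14\Delta\overline{v^2}+\tfrac12[vD_-v]-\tfrac12\overline{fv},\label{lag}
\end{gather}
where
$$m_0=\overline{fD_+v+GD_+a}-[\tfrac12(D_+v)^2+\tfrac12|\nabla v|^2+aG],\qquad m_1=[v_t\nabla v]-\overline{f\nabla v+G\nabla a}.$$
By (\ref{acond}) and Lemma \ref{flux}, $m_0$ and $m_1$ have $L^1_{\tau,y}$ norm $O(\mathcal E)$.

Fix $h$. Let primes denote the quantities built from $v^h$, $a^h$, $f^h$, evaluated at $(\tau,y')$. Let $\varpi(y)=\langle y\rangle$, with all derivatives of $\varpi$ evaluated at $y-y'$, and set
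$$\mathcal M(\tau)=\iint\nabla\varpi\cdot(j\rho'-\rho j')\,dy\,dy'.$$
Then $|\mathcal M|\lesssim\mathcal E^2$ by (\ref{nullflux}). By (\ref{cons}),
\begin{equation}\label{dM}
\frac{d\mathcal M}{d\tau}=\iint\nabla^2\varpi:(\Sigma\rho'+\rho\Sigma'-j\otimes j'-j'\otimes j)+\Delta\varpi\,(\overline{\mathcal L}\rho'+\rho\overline{\mathcal L}')\,dy\,dy'+\mathcal R .
\end{equation}
Here $\mathcal R$ collects the terms containing $m_0$ and $m_1$, and $\int|\mathcal R|\,d\tau\lesssim\mathcal E^2$.

The matrix in parentheses equals $\int_I\int_Iz\otimes z\,dt\,dt'$, where $z=D_+v'\,\nabla v-D_+v\,\nabla v'$. Since $\varpi$ is convex, its contribution is nonnegative. Next,
$$\Delta\varpi=\frac{n-1}{\langle y\rangle}+\frac1{\langle y\rangle^3},\qquad-\Delta^2\varpi=\frac{(n-1)(n-3)}{\langle y\rangle^3}+\frac{6(n-3)}{\langle y\rangle^5}+\frac{15}{\langle y\rangle^7}.$$
As $n\geq3$, the second term of (\ref{lag}) also contributes a nonnegative amount. The first term of (\ref{lag}), integrated in $\tau$, dominates $\int_I\int a|v|^{p+1}H^h$.

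For the third term, Hardy's inequality in $\mathbf R^n$ gives, at $t=0$ and $t=T$,
$$\int d\tau\iint\frac{|vD_-v|}{\langle y-y'\rangle}\rho'\,dy\,dy'\lesssim\mathcal E\,\|\nabla v(t)\|_{L^2_x}\|D_-v(t)\|_{L^2_x}\lesssim\mathcal E^2 .$$
The last term contributes $O(\int_I\int|f||v|H^h)$. The terms in $\overline{\mathcal L}'$ are the same, with $-h$ in place of $h$. Integrating (\ref{dM}) in $\tau$ proves the theorem. $\Box$\vspace{3mm}

Lemma \ref{flux} and Theorem \ref{mor} are rotation invariant, so $e_1$ may be replaced by any of the vectors $\pm e_1,\dots,\pm e_d$.

\section{Weighted estimates for the linear wave equation}
\begin{definition}
A Borel set $Y\subset\mathbf R^{1+d}$ is $\mathfrak m$-thin if $|\{x:(\varphi(x),x)\in Y\}|\leq\mathfrak m$ for every $1$-Lipschitz function $\varphi$.
\end{definition}

In this section $\psi=e^{\pm it|\nabla|}\phi$. By conjugation it suffices to treat the sign $+$. We use the coordinates $\tau=t-x_1$, $\sigma=t+x_1$ and $y$.

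\begin{lemma}\label{thin}
If $Y$ is $\mathfrak m$-thin and $\hat\phi$ is supported in $|\xi|\sim N$, then
\begin{equation}
\|\psi\|_{L^2(Y)}\lesssim(\mathfrak m/N)^{\frac1{d+1}}\|\phi\|_{\dot H^{1/2}} .
\end{equation}
\end{lemma}
\emph{Proof:} Write $\xi=(\xi_1,\eta)$ and $k=\frac12(|\xi|+\xi_1)$. Then
$$t|\xi|+x\cdot\xi=k\sigma+\eta\cdot y+\frac{\tau|\eta|^2}{4k},\qquad\frac{d\xi}{|\xi|}=\frac{dk\,d\eta}k .$$
Normalize $\|\phi\|_{\dot H^{1/2}}=1$, and let $\psi_K$ be the part of $\psi$ with $K<k\leq2K$. Then $\psi_K=\mathcal T\gamma$ with $\|\gamma\|_{L^2_{\sigma,y}}^2\lesssim K^{-1}$, where
$$\mathcal T\gamma=\int e^{i(k\sigma+\eta\cdot y+\tau|\eta|^2/4k)}\chi(k/K)\hat\gamma(k,\eta)\,dk\,d\eta .$$
Here $\chi$ is smooth, equals one on $[1,2]$, and is supported in $[\frac12,4]$. Evaluating the Gaussian integral in $\eta$ shows that the convolution kernel of $\mathcal{TT}^*$ is bounded by a constant times
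\begin{equation}\label{ker}
(K/|\tau|)^{n/2}\,K\,\langle K(\sigma-|y|^2/\tau)\rangle^{-2}.
\end{equation}

Fix $\ell>0$ and cut the $\tau$ axis into intervals $J$ of length $K\ell^2$. Each surface $\sigma-|y|^2/\tau=\text{const}$ is a light cone, on which $d\tau\,dy\leq2\,dx$. Thus $Y$ has $d\tau\,dy$ measure at most $4\mathfrak m$ on each translate of such a surface. By (\ref{ker}) and Schur's test, the part of $1_Y\mathcal{TT}^*1_Y$ joining nonadjacent intervals has norm $O(\mathfrak m\ell^{-n})$. Therefore
\begin{equation}\label{split}
\|\psi_K\|_{L^2(Y)}^2\lesssim K^{-1}\Big(\sup_J\|\mathcal T\|^2_{L^2\to L^2(Y\cap\{\tau\in J\})}+\mathfrak m\ell^{-n}\Big).
\end{equation}
By Plancherel's theorem the supremum is $O(K\ell^2)$. Choosing $\ell^{d+1}=\mathfrak m/K$ gives
\begin{equation}\label{Kbound}
\|\psi_K\|_{L^2(Y)}^2\lesssim(\mathfrak m/K)^{\frac2{d+1}} .
\end{equation}
If $\xi_1\geq0$, then $k\sim N$ and we are done. The part with $\xi_1<0$ is treated by reflection. $\Box$\vspace{3mm}

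To improve this at low frequencies we use \cite[Theorem 1.2]{CIW}, for the paraboloid in $\mathbf R^{1+n}=\mathbf R^d$.

\begin{theorem}\label{ciw}
Let $R\geq1$, $\epsilon>0$ and $\omega\geq0$, and let $\gamma\in L^2(\mathbf R^n)$ have Fourier support in $|\eta|\leq4$. For every ball $B_R\subset\mathbf R^{1+n}$ of radius $R$,
\begin{equation}
\int_{B_R}|e^{it\Delta}\gamma|^2\omega\lesssim_\epsilon R^\epsilon\sup_{\mathbf T}\Big(\int_{\mathbf T}\omega^{\frac{d+1}2}\Big)^{\frac2{d+1}}\|\gamma\|_{L^2}^2,
\end{equation}
where $\mathbf T$ ranges over tubes of length $R$ and radius $R^{1/2}$.
\end{theorem}
\emph{Proof:} See \cite{CIW}. $\Box$\vspace{3mm}

If $0\leq\omega\leq1$ and $\int_{\mathbf T}\omega\leq\mathfrak a$ for all tubes, it follows that
\begin{equation}\label{strip}
\int_{|t|\leq R}\int|e^{it\Delta}\gamma|^2\omega\,dy\,dt\lesssim_\epsilon R^\epsilon\mathfrak a^{\frac2{d+1}}\|\gamma\|_{L^2}^2 .
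\end{equation}
Indeed, cut the strip into cubes of side $CR$ and use $TT^*$. Adjacent cubes are covered by Theorem \ref{ciw}. Between nonadjacent cubes the frequency localized kernel is $O(|y-y'|^{-A})$ for every $A$, so Schur's test gives $O(\min(1,\mathfrak a))$.

Now fix the constants
\begin{equation}
\alpha=\frac12-\kappa,\qquad\beta=\frac\alpha{12(d+1)} .
\end{equation}
The hypothesis $s>\frac34$ is exactly the condition $\alpha>0$.

\begin{lemma}\label{sparse}
Let $L,A\geq1$ and $\mathfrak m=L^{d+\kappa}$. Suppose that $Y$ is $\mathfrak m$-thin and that, for all $\tau$, $y_0$ and $\ell\geq1$,
\begin{equation}\label{morrey}
\int_{|y-y_0|\leq\ell}\int1_Y\,d\sigma\,dy\leq A\,\mathfrak m\,L^{\alpha-2}\,\ell .
\end{equation}
If $\hat\phi$ is supported in $|\xi|\leq2$, then
\begin{equation}
\|\psi\|_{L^2(Y)}\lesssim A^{\frac1{d+1}}L^{1-3\beta}\|\phi\|_{\dot H^{1/2}} .
\end{equation}
\end{lemma}
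\emph{Proof:} Keep the notation of Lemma \ref{thin}; now $K\leq2$. Insert in $\mathcal T$ a smooth cutoff to $|\eta|\leq4$. This convolves the kernel in $y$ with an integrable function, so (\ref{split}) still holds.

The kernel of $\mathcal{TT}^*$ is now also $O(K\min(1,(K/|\tau|)^{n/2}))$. The set $Y$ has $d\sigma\,dy$ measure at most $2\mathfrak m$ on each hyperplane $\tau=\text{const}$. Since $n\geq3$, Schur's test gives $\|\psi_K\|_{L^2(Y)}^2\lesssim\mathfrak mK$. Hence the pieces with $K\leq L^{-d-1}$ contribute $O(1)$ in total. There remain $O(\log2L)$ values of $K$.

Put $\omega(\tau,y)=\min(1,K\int1_Y\,d\sigma)$. By Bernstein's inequality and Plancherel's theorem in $\sigma$,
$$\int1_Y|\mathcal T\gamma|^2\,d\sigma\lesssim\omega(\tau,y)\int_{k\sim K}|e^{-i\tau\Delta/4k}\gamma_k(y)|^2\,dk ,$$
where $\gamma_k$ is the Fourier transform of $\gamma$ in $\sigma$, with the cutoffs applied. Let $\ell\geq1$. For each $k$, use the time variable $\tau/4k$ and apply (\ref{strip}) with $R=\ell^2$. A tube is covered by $O(\ell)$ balls of radius $\ell$, so (\ref{morrey}) lets us take $\mathfrak a\sim KA\mathfrak mL^{\alpha-2}\ell^3$. Then (\ref{split}) gives
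$$\|\psi_K\|_{L^2(Y)}^2\lesssim_\epsilon\ell^\epsilon\big(KA\mathfrak mL^{\alpha-2}\ell^3\big)^{\frac2{d+1}}+\mathfrak mK^{-1}\ell^{-n}.$$
Write $K=L^{\kappa-1}\tilde K$ and $\ell=L\tilde\ell$. Since $2\alpha=1-2\kappa$, this estimate and (\ref{Kbound}) become
\begin{gather*}
L^{-2}\|\psi_K\|_{L^2(Y)}^2\lesssim_\epsilon\ell^\epsilon(AL^{-\alpha}\tilde K\tilde\ell^3)^{\frac2{d+1}}+(\tilde K\tilde\ell^n)^{-1},\\
L^{-2}\|\psi_K\|_{L^2(Y)}^2\lesssim\tilde K^{-\frac2{d+1}} .
\end{gather*}
If $\tilde K\geq L^{\alpha/3}$, use the second bound. Otherwise use the first, with $\tilde K\tilde\ell^n=L^{2\alpha/3}$. Then $\tilde\ell\geq1$, so $\tilde\ell^3\leq\tilde\ell^n$, and also $\ell\leq L^C$. In both cases
$$\|\psi_K\|_{L^2(Y)}\lesssim_\epsilon A^{\frac1{d+1}}L^{1-4\beta+C\epsilon}.$$
Take $\epsilon$ small and sum in $K$. $\Box$\vspace{3mm}

The inhomogeneous estimates follow with a logarithmic loss.

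\begin{lemma}\label{ret}
Let $P=P_N$, or let $P=P_{\leq1}$ and $N=1$. Let $Y$ and $Y'$ be $\mathfrak m$-thin. Suppose $\|\psi\|_{L^2(Y)}\leq C_Y\|\phi\|_{\dot H^{1/2}}$ whenever $\hat\phi$ is supported in the support of the symbol of $P$, and likewise for $Y'$. Set $\Lambda=2+\mathfrak m+N+N^{-1}$ and
$$\mathcal I\zeta=\int_{t'<t}e^{\pm i(t-t')|\nabla|}|\nabla|^{-1}P\zeta(t')\,dt'.$$
Then
\begin{gather}
\|\mathcal I\|_{L^{r'}\to L^2(Y)}\lesssim C_Y,\qquad\|\mathcal I\|_{L^2(Y')\to L^r\cap L_t^\infty\dot H^{1/2}}\lesssim C_{Y'},\label{ck}\\
\|\mathcal I\|_{L^2(Y')\to L^2(Y)}\lesssim C_YC_{Y'}\log\Lambda+\Lambda^{-1}.\label{whit}
\end{gather}
The same holds for the integral over $t'>t$.
\end{lemma}
\emph{Proof:} Since $r'<2<r$, (\ref{ck}) follows from duality, (\ref{str}) and the lemma of \cite{CK}.

For (\ref{whit}), make a Whitney decomposition of $\{t'<t\}$ into products of dyadic intervals. Each product gives an operator of norm $O(C_YC_{Y'})$. At a fixed scale each interval occurs $O(1)$ times, so each scale contributes $O(C_YC_{Y'})$. We use this for the scales in $[\Lambda^{-C},\Lambda^C]$.

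For the other scales, the dispersive estimate bounds the kernel by $N^{n}\langle N(t-t')\rangle^{-n/2}$. The time slices of $Y$ and $Y'$ have measure at most $\mathfrak m$. As $n\geq3$, Schur's test gives $O(\Lambda^{-1})$ if $C=C(d)$ is large. $\Box$

\section{Global well-posedness}
The following a priori estimate will be used twice. Call $c:\mathbf R^{1+d}\to[0,1]$ \emph{causally decreasing} if $c(t+\theta,x+h)\leq c(t,x)$ whenever $|h|\leq\theta$.

\begin{theorem}\label{apriori}
There are $\delta_0,\eta_0>0$ with the following property. Let $c$ be causally decreasing and let $I=[0,T]$. Suppose $(u,u_t)\in C(I;\mathcal H^{1/2})$, $u\in L^r$, $cF(u)\in L^{r'}$, and
\begin{equation}
u_{tt}-\Delta u+cF(u)=0 .
\end{equation}
Put $v=P_{\leq1}u$ and $w=u-v$. Assume that, for some $\delta\leq\delta_0$,
\begin{equation}\label{small}
E(v(0))\leq\delta^2,\qquad\|(w,w_t)(0)\|_{\mathcal H^{1/2}}\leq\delta,
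\end{equation}
and that
\begin{equation}\label{pot}
\|c|w|^{p-1}\|_{L^{(d+1)/2}(I\times\mathbf R^d)}\leq\eta_0 .
\end{equation}
Then, with constants independent of $T$ and $c$,
\begin{equation}\label{concl}
\|v\|_{L^\infty(I\times\mathbf R^d)}+\|w\|_{L^r(I\times\mathbf R^d)}\lesssim\delta .
\end{equation}
\end{theorem}
\emph{Proof:} We divide the proof into six steps.\medskip

\noindent\textbf{Step 1: The equation for $v$.} Let $a(t,x)=\int_0^1c(t-\theta,x)\,d\theta$, so that $b=c(t-1,x)-c(t,x)$. Since $a$ is causally decreasing, (\ref{acond}) holds. Also $0\leq a-c\leq b$. Put
$$V=a|v|^{p-1},\qquad F_1=aF(v),\qquad F_2=cF(u)-aF(v).$$
Then $v$ solves (\ref{veq}) with $f=P_{>1}F_1-P_{\leq1}F_2$, and $f\in L^1_tL^2_x$ by Bernstein's inequality. Moreover $w_{tt}-\Delta w=-f-F_2$. Pointwise,
\begin{equation}\label{Gdef}
|\nabla F_1|+|F_2|\lesssim\mathcal G:=V(|\partial v|+|w|)+c|w|^p+b|v|^p .
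\end{equation}
The operator $\Delta^{-1}\nabla P_{>1}$ has an integrable kernel that decays rapidly at infinity. Hence
\begin{equation}\label{fbound}
|f|\leq\mathcal K*_x\mathcal G,\qquad\int\langle h\rangle\mathcal K(h)\,dh\lesssim1,
\end{equation}
for a fixed $\mathcal K\geq0$.

The quantity $\mathcal E$ is continuous in $T$. So we may assume $\mathcal E\leq2\delta^2$, provided we improve this to $\mathcal E\leq\frac32\delta^2$. By Lemma \ref{flux} and the Sobolev and Bernstein inequalities, $\|v\|_{L^\infty}\lesssim\delta$. In particular $|v|\leq1$. By (\ref{exps}) and Lemma \ref{flux},
\begin{equation}\label{bterm}
\|b|v|^p\|_{L^{r'}}\leq\Big(\int_I\int b|v|^{p+1}\Big)^{1/r'}\lesssim\delta^{2/r'},\qquad\frac2{r'}>1 .
\end{equation}

\noindent\textbf{Step 2: Function spaces.} Let
$$Y_L=\{(t,x)\in I\times\mathbf R^d:L^{-2}<V\leq4L^{-2}\}.$$
This set is empty unless $L\gtrsim\delta^{-(p-1)/2}$, and we only consider such $L$. On $Y_L$,
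\begin{equation}\label{lower}
a|v|^{p+1}\geq V^{\frac{p+1}{p-1}}\geq L^{-d-\kappa}.
\end{equation}
By Lemma \ref{flux}, $Y_L$ and its spatial translates $Y_L^h$ are $L^{d+\kappa}$-thin. Define
\begin{equation}
\|\zeta\|_S=\|\zeta\|_{L^r}+\sup_{L,h}L^{\beta-1}\|\zeta\|_{L^2(Y_L^h)},\qquad\|\zeta\|_{\mathcal N}=\sup_{\|\zeta'\|_S\leq1}\int_I\int|\zeta\zeta'| .
\end{equation}
These norms depend only on $|\zeta|$ and are invariant under spatial translations. Thus convolution with an integrable kernel is bounded on both. Let $\eta=\eta_0+\delta^{(p-1)\beta}$, so that $\sum_LL^{-2\beta}\lesssim\eta$. By H\"older's inequality and (\ref{pot}),
\begin{equation}\label{prod}
\|(V+c|w|^{p-1})^h\,\zeta\|_{\mathcal N}\lesssim\eta\|\zeta\|_S .
\end{equation}

Since $3\beta<\frac{1-\kappa}{d+1}$, Lemma \ref{thin} shows that at frequency $N$ we may take
$$C_{Y_L^h}\lesssim L^{1-3\beta}N^{-\frac1{d+1}}$$
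in Lemma \ref{ret}. The spare powers of $L^{-\beta}$ absorb the logarithms of $L$. We obtain two linear estimates. If $\psi$ has Fourier support in $|\xi|\geq1$, then
\begin{equation}\label{hi}
\|\psi\|_S+\|\psi\|_X\lesssim\|(\psi,\psi_t)(0)\|_{\mathcal H^{1/2}}+\|\psi_{tt}-\Delta\psi\|_{\mathcal N}.
\end{equation}
If $\psi_{tt}-\Delta\psi=P_{\leq1}\zeta$ with zero data, then
\begin{equation}\label{lo}
\|\partial\psi\|_S\lesssim\|\zeta\|_{\mathcal N}.
\end{equation}

To see this, note that by duality it suffices to treat sources in $L^{r'}$, and sources supported in one set $Y_L^h$ and measured by $L^{1-\beta}\|\cdot\|_{L^2}$. In (\ref{hi}), the bound from $L^{r'}$ to $X$ is (\ref{str}). Every other bound gains a negative power of $N$, and so can be summed over $N\gtrsim1$. In (\ref{lo}), Lemma \ref{ret} loses at most $N^{-2/(d+1)}\log(2/N)\lesssim N^{-1/2}$ at frequency $N\leq1$, while the derivative gains a factor $N$.

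Set $\Phi=\|\partial v\|_S$ and $Z=\|w\|_S$. They are finite because $T<\infty$. By (\ref{fbound}), (\ref{bterm}) and (\ref{prod}),
\begin{equation}\label{fN}
\|f\|_{\mathcal N}+\|F_2\|_{\mathcal N}\lesssim\|\mathcal G\|_{\mathcal N}\lesssim\eta(\Phi+Z)+\delta^{2/r'}.
\end{equation}

\noindent\textbf{Step 3: High frequencies.} By (\ref{small}), (\ref{hi}) and (\ref{fN}),
\begin{equation}\label{Z}
Z\lesssim\delta+\eta(\Phi+Z).
\end{equation}

\noindent\textbf{Step 4: The Morawetz integral.} We have $H\lesssim\delta^2$ and $\|v^{h}-v\|_S\leq|h|\Phi$. So (\ref{fbound}) gives
$$\sup_h\int_I\int|f||v|H^h\lesssim\sup_h\int_I\int\mathcal G|v|H^h+\delta^2\|\mathcal G\|_{\mathcal N}\Phi .$$
By Young's inequality and $c\leq a$, for any $\epsilon>0$,
$$\mathcal G|v|\leq\epsilon a|v|^{p+1}+C_\epsilon\big(V|\partial v|^2+Vw^2+c|w|^{p+1}\big)+b|v|^{p+1}.$$
With (\ref{prod}) and Lemma \ref{flux}, Theorem \ref{mor} now gives
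$$\mathcal B\lesssim\epsilon\mathcal B+C_\epsilon\delta^2(\delta+\Phi+Z)^2.$$
Since $\mathcal B<\infty$, we conclude that
\begin{equation}\label{B}
\mathcal B^{1/2}\lesssim\delta(\delta+\Phi+Z).
\end{equation}

\noindent\textbf{Step 5: Low frequencies.} We estimate $D_+v$. Split $Y_L$ according to the size of the Morawetz weight:
\begin{align*}
Y_{L,0}&=Y_L\cap\{W\leq L^{\alpha-2}\},\\
Y_{L,i}&=Y_L\cap\{2^{i-1}L^{\alpha-2}<W\leq2^iL^{\alpha-2}\},\qquad i\geq1 .
\end{align*}
For $i\geq1$, (\ref{Bdef}) and $\beta<\alpha/2$ give
\begin{equation}\label{bad}
L^{\beta-1}\|D_+v\|_{L^2(Y^h_{L,i})}\lesssim2^{-i/2}\mathcal B^{1/2}.
\end{equation}
Let $S_0$ be defined like $S$, with $Y_{L,0}$ in place of $Y_L$. Then
\begin{equation}\label{SS0}
\|D_+v\|_S\lesssim\|D_+v\|_{S_0}+\mathcal B^{1/2}.
\end{equation}

Fix $\tau$, and suppose that the cylinder $|y-y_0|\leq\ell$ in this hyperplane meets $Y_{L,i}$, where $\ell\geq1$. Evaluating $W$ at a common point gives
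$$\int_{|y-y_0|\leq\ell}g\,dy\leq3\ell\,2^iL^{\alpha-2}.$$
By (\ref{lower}), $Y_{L,i}$ therefore satisfies (\ref{morrey}) with $A=6\cdot2^i$, and so do its translates. Lemmas \ref{sparse} and \ref{ret} now imply the following. If $\psi$ has Fourier support in $|\xi|\leq2$ and
$$\psi_{tt}-\Delta\psi=P_{\leq1}\Big(\zeta+\sum_{L,i}\zeta_{L,i}\Big),$$
with $\zeta_{L,i}$ supported in $Y_{L,i}$, then
\begin{equation}\label{good}
\|\psi\|_{S_0}\lesssim\|(\psi,\psi_t)(0)\|_{\mathcal H^{1/2}}+\|\zeta\|_{L^{r'}}+\sum_{L,i}2^{\frac i{d+1}}L^{1-\beta}\|\zeta_{L,i}\|_{L^2}.
\end{equation}

Write $v=v_{(1)}+v_{(2)}$, where $v_{(2)}$ has zero data and source $-P_{\leq1}F_2$. By (\ref{lo}) and (\ref{fN}),
$$\|\partial v_{(2)}\|_S\lesssim\delta+\eta(\Phi+Z).$$
The function $\psi=D_+v_{(1)}$ solves
$$\psi_{tt}-\Delta\psi=-P_{\leq1}\big((D_+a)F(v)+pVD_+v\big).$$
Its data are $O(\delta)$ in $\mathcal H^{1/2}$. For the linear terms in the data, this follows from the energy bound and the Fourier support. For the term $P_{\leq1}F_1(0)$ in $\psi_t(0)$, we use $|v|\leq1$ and $\frac{2dp}{d+1}\geq p+1$:
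$$\|F_1(0)\|_{\dot H^{-1/2}}\lesssim\|F_1(0)\|_{L_x^{2d/(d+1)}}\leq\Big(\int|v(0)|^{p+1}dx\Big)^{\frac{d+1}{2d}}\lesssim\delta .$$
The source $(D_+a)F(v)$ is $O(\delta)$ in $L^{r'}$, by (\ref{bterm}). For $\zeta_{L,i}=-p1_{Y_{L,i}}VD_+v$, use the definition of $\Phi$ when $i=0$ and (\ref{bad}) when $i\geq1$. This gives
$$L^{1-\beta}\|\zeta_{L,i}\|_{L^2}\lesssim L^{-2\beta}2^{-i/2}(\Phi+\mathcal B^{1/2}).$$
The sum in (\ref{good}) is therefore $O(\eta(\Phi+\mathcal B^{1/2}))$. By (\ref{SS0}),
$$\|D_+v\|_S\lesssim\delta+\mathcal B^{1/2}+\eta(\Phi+Z).$$
The same argument applies to each of the derivatives $\partial_t\pm\partial_{x_m}$, with its own weight $W$ and its own splitting of $Y_L$. These derivatives span $\partial$. Using (\ref{B}),
\begin{equation}\label{Phi}
\Phi\lesssim\delta+(\eta+\delta)(\Phi+Z).
\end{equation}

\noindent\textbf{Step 6: Closing the estimates.} If $\eta_0$ and $\delta_0$ are small, (\ref{Z}) and (\ref{Phi}) give $\Phi+Z\lesssim\delta$. Then by (\ref{fN}),
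$$\mathcal E\leq\delta^2+\|f\|_{\mathcal N}\Phi\leq\delta^2+C(\eta\delta+\delta^{2/r'})\delta\leq\tfrac32\delta^2 .$$
This closes the continuity argument and proves (\ref{concl}). $\Box$\vspace{3mm}

Now let $(u_0,u_1)\in\mathcal H^s\cap\mathcal H^{1/2}$. We decrease $\eta_0$ if necessary, and then fix $\delta\leq\delta_0$ small in terms of $\eta_0$. Rescale so that frequency $\lambda$ becomes frequency one. By dominated convergence, as $\lambda\to\infty$,
$$\lambda^{-\kappa}\|P_{\leq\lambda}(u_0,u_1)\|_{\mathcal H^1}^2+\|P_{>\lambda/2}(u_0,u_1)\|_{\mathcal H^s}^2\to0 .$$
Also $\int|v|^{p+1}dx\lesssim\|v\|_{\dot H^s}^{p-1}\|v\|_{\dot H^1}^2$, by the H\"older and Sobolev inequalities. We may therefore assume that the rescaled data satisfy
\begin{equation}\label{norm}
\begin{gathered}
E(v(0))<\delta^2,\qquad\|(w,w_t)(0)\|_{\mathcal H^{1/2}}<\delta,\\
\sum_{N>1}N^{2s-1}\|P_N(u_0,u_1)\|_{\mathcal H^{1/2}}^2<\delta^2 .
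\end{gathered}
\end{equation}

\begin{theorem}\label{gwp}
Under $(\ref{norm})$, the solution of $(\ref{eq})$ exists on $[0,\infty)$, and
\begin{equation}\label{gwpb}
\|v\|_{L^\infty([0,\infty)\times\mathbf R^d)}+\|w\|_{L^q([0,\infty)\times\mathbf R^d)}\lesssim\delta .
\end{equation}
\end{theorem}
\emph{Proof:} Let $[0,T]$ lie in the lifespan, and suppose that $\|w\|_{L^q}^{p-1}\leq\eta_0$ there. Theorem \ref{apriori} applies with $c=1$, and its proof gives $\Phi\lesssim\delta$. Put
$$Z_s^2=\sum_{N>1}N^{2s-1}(\|u_N\|_S+\|u_N\|_X)^2 .$$
This is finite by Lemma \ref{local}, since $\|u_N\|_S\lesssim(1+T^{1/2})\|u_N\|_X$ for $N>1$. We have $|u|^{p-1}\lesssim V+|w|^{p-1}$ and
$$\|u^h-u\|_S\lesssim|h|\Phi+\sum_{M>1}\min(1,M|h|)\|u_M\|_S .$$
Hence, by (\ref{diff}) and (\ref{prod}),
$$\|P_NF(u)\|_{\mathcal N}\lesssim\eta\Big(N^{-1}\Phi+\sum_{M>1}\min(1,M/N)\|u_M\|_S\Big).$$
Since $0<s-\frac12<1$, (\ref{hi}) and Schur's test give $Z_s\lesssim\delta+\eta(\Phi+Z_s)$. Thus $Z_s\lesssim\delta$, and (\ref{emb}) gives $\|w\|_{L^q}\lesssim\delta$.

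By continuity, (\ref{gwpb}) holds on the whole forward lifespan. Finally, $|v|\leq1$, $q>p+1$ and Lemma \ref{flux} give $\|v\|_{L^q([0,T]\times\mathbf R^d)}^q\lesssim T$. By Lemma \ref{local}, the lifespan is infinite. $\Box$

\section{Proof of scattering}
By time reversal and Lemma \ref{local}, Theorem \ref{main} reduces to the following statement.

\begin{theorem}\label{scat}
The solution in Theorem $\ref{gwp}$ lies in $L^q([0,\infty)\times\mathbf R^d)$.
\end{theorem}

For $\mu>0$, consider the cones
$$\Gamma^+=\{|x|<t+\mu^{-1}\},\qquad\Gamma^-=\{|\tilde x|<\mu^{-1}-\tilde t\}.$$
We map $z=(t,x)\in\Gamma^+$ to $\tilde z=(\tilde t,\tilde x)\in\Gamma^-$ by
\begin{equation}
\tilde t\pm|\tilde x|=\frac{t\pm|x|}{1+\mu(t\pm|x|)},\qquad\frac{\tilde x}{|\tilde x|}=\frac x{|x|}.
\end{equation}
This is a conformal diffeomorphism that preserves the causal order. It tends to the identity in $C^\infty_{loc}$ as $\mu\to0$. Its conformal factor is
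\begin{equation}
\Omega=\frac1{(1+\mu t)^2-\mu^2|x|^2}=(1-\mu\tilde t)^2-\mu^2|\tilde x|^2,\qquad d\tilde z=\Omega^{d+1}dz .
\end{equation}
We transform fields by $\tilde u=\Omega^{-(d-1)/2}u$ and sources by $\tilde\zeta=\Omega^{-(d+3)/2}\zeta$. This preserves the equation $u_{tt}-\Delta u=\zeta$, the $L^{r'}$ norm of sources, and the pairing $\int u\zeta$. It sends $F(u)$ to $\Omega^\nu F(\tilde u)$, where $\nu=\frac12(p(d-1)-d-3)>0$. Moreover,
\begin{equation}\label{dens}
|\tilde u|^r\,d\tilde z=|u|^r\,dz,\qquad(\Omega^\nu|\tilde u|^{p-1})^{\frac{d+1}2}\,d\tilde z=|u|^q\,dz .
\end{equation}

The next lemma is a form of the classical conformal invariance of $\mathcal H^{1/2}$, see \cite{G}. For a free wave $\psi$, let $\|\psi\|$ denote the $\mathcal H^{1/2}$ norm of its data.

\begin{lemma}\label{conf}
For each free wave $\psi$ there is a free wave $\psi^\mu$ on $\mathbf R^{1+d}$ with $\psi^\mu=\tilde\psi$ on $\Gamma^-$ and $\|\psi^\mu\|\leq\|\psi\|$.
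\end{lemma}
\emph{Proof:} For real $\zeta\in C_c^\infty$, let $Q(\zeta)$ be the squared norm of the functional $\psi\mapsto\int\psi\zeta$ on the Hilbert space of free waves. By Plancherel's theorem, $Q(\zeta)$ is a constant multiple of $\int|\hat\zeta(|\xi|,\xi)|^2|\xi|^{-1}d\xi$. Hence
$$Q(\zeta)=c_d\iint\frac{\zeta(z)\zeta(z')\,dz\,dz'}{\big(|x-x'|^2-(t-t'-i0)^2\big)^{(d-1)/2}} .$$
Our map multiplies $|x-x'|^2-(t-t')^2$ by $\Omega(z)\Omega(z')$. It is analytic and preserves time orientation, so it respects the boundary value. Also $\tilde\zeta\,d\tilde z=\Omega^{(d-1)/2}\zeta\,dz$. Therefore $Q(\tilde\zeta)=Q(\zeta)$ for $\zeta\in C_c^\infty(\Gamma^+)$, and
$$\Big|\int\tilde\psi\tilde\zeta\,d\tilde z\Big|\leq\|\psi\|\,Q(\tilde\zeta)^{1/2}\qquad\text{for all }\tilde\zeta\in C_c^\infty(\Gamma^-).$$
The Riesz representation theorem now gives $\psi^\mu$. $\Box$\vspace{3mm}

\noindent\emph{Proof of Theorem $\ref{scat}$:} The bounded region $\Gamma^-\cap\{\tilde t\geq0\}$ is the image of the region above a hyperboloid,
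$$\mathcal D_\mu=\{t\geq0:\ t+\mu(t^2-|x|^2)\geq0\}.$$
Let $\mathcal R_\mu=\{t\geq0\}\setminus\mathcal D_\mu$. We first treat $\mathcal R_\mu$, then identify the transformed data, and then apply Theorem \ref{apriori}.\medskip

\noindent\textbf{The region below the hyperboloid.} For large $R$, the data cut off to $|x|\geq R/2$ are small in $\mathcal H^s\cap\mathcal H^{1/2}$. By Lemma \ref{local} and Theorem \ref{gwp}, $u$ lies in $L^q\cap L^r$ on the set
$$\{0\leq t\leq1\}\cup\{t\geq0,\ |x|\geq t+R\}.$$
This set contains $\mathcal R_\mu$ for small $\mu$. Indeed, a point of $\mathcal R_\mu$ with $|x|<t+R$ satisfies $t<\mu R(2t+R)$. Also $1_{\mathcal R_\mu}\to0$ almost everywhere as $\mu\to0$. Therefore
\begin{equation}\label{below}
u\in L^r(\mathcal R_\mu),\qquad\lim_{\mu\to0}\|F(u)\|_{L^{r'}(\mathcal R_\mu)}=0 .
\end{equation}

\noindent\textbf{The transformed data.} Let $u_{lin}$ be the free wave with data $(u_0,u_1)$, and define the free wave
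$$\psi_\mu=u_{lin}-\int_{\mathbf R}\frac{\sin((t-t')|\nabla|)}{|\nabla|}(1_{\mathcal R_\mu}F(u))(t')\,dt'.$$
By (\ref{str}) and (\ref{below}), $\|\psi_\mu-u_{lin}\|\to0$. No point of $\mathcal R_\mu$ lies in the causal future of $\mathcal D_\mu$. So on $\mathcal D_\mu$ only the times $t'<t$ contribute to this integral. Writing $\mathcal E_+$ for the retarded solution operator, we get
\begin{equation}\label{duh}
u=\psi_\mu-\mathcal E_+(1_{\mathcal D_\mu}F(u))\qquad\text{on }\mathcal D_\mu .
\end{equation}
Let $\Psi_\mu$ be the free wave that Lemma \ref{conf} assigns to $\psi_\mu$. Then $\limsup\|\Psi_\mu\|\leq\|u_{lin}\|$. Since the conformal map tends to the identity, $\Psi_\mu\to u_{lin}$ in distributions, and hence weakly. Weak convergence together with the norm bound gives
\begin{equation}
\|\Psi_\mu-u_{lin}\|\to0 .
\end{equation}
The first two quantities in (\ref{norm}) are continuous functions on $\mathcal H^{1/2}$. So we may fix $\mu$ such that the data of $\Psi_\mu$ satisfy (\ref{small}).\medskip

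\noindent\textbf{The region above the hyperboloid.} Fix $T<\infty$. Let $\mathcal P$ be the image of $\Gamma^+\cap\{t\leq T\}$, and set
$$c=\min(1,\Omega^\nu)\text{ on }\mathcal P,\qquad c=0\text{ elsewhere}.$$
The set $\mathcal P$ contains its own causal past, and $\Omega$ decreases along future causal directions in $\Gamma^-$. So $c$ is causally decreasing. Also $c=\Omega^\nu$ on $\mathcal P\cap\{\tilde t\geq0\}$.

Let $\zeta=1_{\mathcal D_\mu\cap\{t\leq T\}}F(u)\in L^{r'}$, extend $\tilde\zeta$ by zero, and define
$$U=\Psi_\mu-\mathcal E_+\tilde\zeta\qquad\text{on }[0,\mu^{-1}]\times\mathbf R^d .$$
The conformal transformation commutes with $\mathcal E_+$. For test functions this is uniqueness for the Cauchy problem, and it extends to $L^{r'}$ by (\ref{str}). Thus (\ref{duh}) shows that $U=\tilde u$ on $\mathcal P\cap\{\tilde t\geq0\}$. Consequently
$$U_{\tilde t\tilde t}-\Delta U+cF(U)=0 .$$
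By (\ref{str}), $U$ has the regularity required in Theorem \ref{apriori}, and its data satisfy (\ref{small}).

It remains to verify (\ref{pot}). Write $\hat v=P_{\leq1}U$ and $\hat w=U-\hat v$. The norm $\|c|\hat w|^{p-1}\|_{L^{(d+1)/2}}$ is finite, by (\ref{dens}) and because $\hat v$ is bounded and $\mathcal P\cap\{\tilde t\geq0\}$ is bounded. Suppose that this norm is at most $\eta_0$ on some interval $[0,\tilde T]$. Then, on this interval, (\ref{concl}) gives $|\hat v|\leq\frac12$ and $\|\hat w\|_{L^r}\lesssim\delta$. We bound $(c|\hat w|^{p-1})^{(d+1)/2}$ on the support of $c$ in three regions.
\begin{enumerate}
\item Where $|\hat w|\leq1$, it is at most $|\hat w|^q\leq|\hat w|^r$.
\item Where $|\hat w|>1$ and $|u|\leq1$, we have $|\hat w|\sim|\tilde u|$. By (\ref{dens}) and $|u|^q\leq|u|^r$, it is $O(|\tilde u|^r)=O(|\hat w|^r)$.
\item Where $|\hat w|>1$ and $|u|>1$, we again have $|\hat w|\sim|\tilde u|$, and also $|u|\leq2|w|$ by (\ref{gwpb}). By (\ref{dens}), the integral over this region is $O(\|w\|_{L^q}^q)=O(\delta^q)$.
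\end{enumerate}
Altogether,
$$\|c|\hat w|^{p-1}\|_{L^{(d+1)/2}}\lesssim\delta^{\frac4{d-1}},$$
which is at most $\eta_0/2$ by the choice of $\delta$. By continuity in $\tilde T$, (\ref{pot}) and (\ref{concl}) hold on all of $[0,\mu^{-1}]$. Therefore
$$\|u\|_{L^r(\mathcal D_\mu\cap\{t\leq T\})}=\|U\|_{L^r(\mathcal P\cap\{\tilde t\geq0\})}\lesssim\delta\,(1+\mu^{-(d+1)/r}).$$
This bound does not depend on $T$. With (\ref{below}), it shows that $u\in L^r([0,\infty)\times\mathbf R^d)$.

Finally, (\ref{gwpb}) gives $|u|^q\leq|u|^r+2^q|w|^q$ pointwise. Hence $u\in L^q([0,\infty)\times\mathbf R^d)$. This proves Theorem \ref{scat}, and with it Theorem \ref{main}. $\Box$

\end{document}
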